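\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\PP}{\mathbb{P}}

\title{On graphs with three independent vertices among any seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that any seven vertices of an $n$-vertex graph include three independent ones. How small can its independence number be? Triangle-free graphs show that it can be about $\sqrt n$, and Erd\H{o}s and Hajnal conjectured that the correct exponent lies strictly between $1/3$ and $1/2$. The lower bound in this conjecture was proved by Buci\'c and Sudakov. We prove the upper bound, by constructing such graphs with independence number at most $n^{0.4999}$. The construction also shows that the Ramsey number of the Moser spindle versus a large clique is superquadratic.
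\end{abstract}

\section{Introduction}

How small can the independence number of a graph on $n$ vertices be, if among any seven of its vertices there are three that span no edge? This question of Erd\H{o}s and Hajnal appears in \cite{Er}. Such a graph has no $K_4$ together with a disjoint triangle, and this forces an independent set of size $\Omega(n^{1/3})$. In the other direction, every triangle-free graph has the required property, and there are triangle-free graphs with independence number $n^{1/2+o(1)}$. Erd\H{o}s and Hajnal conjectured that neither of these two exponents is the right one.

The question concerns one case of the function $f(n,s,t)$, the minimum independence number of an $n$-vertex graph in which any $s$ vertices contain an independent set of size $t$. This function was studied by Linial and Rabinovich \cite{LR} for fixed $s$ and $t$, and by Alon and Sudakov \cite{AS}, who obtained sharp estimates for a range of parameters that grow with $n$. For $s=7$ and $t=3$ the lower bounds in these papers give the exponent $1/3$. Buci\'c and Sudakov \cite{BS} proved the first half of the conjecture by showing that $f(n,7,3)\geq n^{5/12-o(1)}$. They expected the second half to fail. Indeed, they considered it very likely that $f(n,2r-1,3)\geq f(n,r-1,2)$, which for $r=4$ says that triangle-free graphs cannot be beaten.

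Here we show that they can be beaten by a power of $n$. Together with the result of \cite{BS} this gives, for all large $n$,
\begin{equation}
\label{e11}
n^{5/12-o(1)}\leq f(n,7,3)\leq n^{0.4999},
\end{equation}
and completes the proof of the conjecture. Since $f(n,6,3)=n^{1/2+o(1)}$, seven is the first value of $s$ at which the exponent of $f(n,s,3)$ drops below $1/2$.

Our construction builds on two earlier ideas. The first is to join points of a high-dimensional sphere when they are far apart. It goes back to Erd\H{o}s and Rogers \cite{ER}; see also \cite{FLS}. The second is due to Hefty, Horn, King and Pfender \cite{HHKP}, who overlay blow-ups of a red and a blue random graph, and delete the edge of the minority color from each two-colored triangle. Their method was applied to odd cycles in \cite{CJMPS}. In these applications the neighborhood of every vertex is independent or has bounded chromatic number, so the independence number is $\Omega(\sqrt n)$. We use the overlay to confine the triangles to copies of a sphere graph. There they are plentiful enough to destroy the large independent sets in the neighborhoods, and so rigid that the condition on seven vertices can be maintained.

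The results are formulated in Section 2 and proved in Section 3. Section 4 describes a consequence for Ramsey numbers and some open problems. Logarithms are natural, subgraphs need not be induced, and $\alpha(G)$ is the independence number of $G$.

\section{The main results}

The upper bound in (\ref{e11}) follows from the next theorem, as $2000/4001<0.4999$.

\begin{theo}
\label{main}
For every sufficiently large $n$ there is a graph $G$ on $n$ vertices in which any seven vertices contain an independent set of size three, and
$$\alpha(G)\leq O\big(n^{2000/4001}\log n\big).$$
\end{theo}

Let $H$ denote the {\em Moser spindle}. It has the seven vertices $w,u,v,a,b,a',b'$, and it is the union of the triangles $abw$, $abu$, $a'b'w$, $a'b'v$ and the edge $uv$. The role of $H$ in this problem was discovered in \cite{BS}, where it is called $H_7$. We deduce Theorem \ref{main} from the following statement.

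\begin{theo}
\label{spindle}
For every sufficiently large integer $q$ there is a graph with at least $q^{48012}/2$ vertices and with independence number $O(q^{24000}\log q)$ which contains neither $K_4$ nor $H$.
\end{theo}

The building block in the proof is a graph whose independence number is much smaller than its average degree. No triangle-free graph has this property.

\begin{theo}
\label{sphere}
Let $q$ be a sufficiently large integer, and put
$$L=q^{5500},\qquad p=q^{-134},\qquad \beta=q^{-148},\qquad \delta=q^{-250}.$$
There is a graph $F$ on $L$ vertices, with a reflexive and symmetric relation on its vertices called {\em nearness}, such that the following hold.
\begin{enumerate}
\item[(i)] $F$ has at least $pL^2/2$ edges, and $\alpha(F)\leq \beta L$.
\item[(ii)] The vertices near any given vertex form an independent set of size at most $\delta L$.
\item[(iii)] If $abx$ and $aby$ are triangles of $F$, then $x$ is near $y$.
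\end{enumerate}
\end{theo}

\section{The proofs}

In the proofs of Theorems \ref{spindle} and \ref{sphere} all asymptotic notation refers to $q\to\infty$. An event holds {\em almost surely} (a.s.) if its probability is $1-o(1)$. Besides the usual Chernoff bounds we use the following standard estimate for a binomial random variable $X$:
\begin{equation}
\label{tail}
\PP(X\geq a)\leq (e\,\mathbb{E}X/a)^a\leq e^{-a}\qquad\mbox{if } a\geq e^2\,\mathbb{E}X .
\end{equation}

\medskip
\noindent
{\bf Proof of Theorem \ref{sphere}.}\,
Consider the unit sphere in $\mathbb{R}^d$, where $d=\lceil 1000\log q\rceil$, with the uniform probability measure and the angular distance. For fixed $0<\theta<90^\circ$, a cap of radius $\theta$ has measure $(\sin\theta+o(1))^d$. The same expression is an upper bound on the measure of any measurable set $A$ of diameter at most $2\theta$. To see this, note that the set $\{rx: x\in A,\ 1-1/d\leq r\leq 1\}$ has Euclidean diameter at most $2\sin\theta+2/d$. By the isodiametric inequality its volume is at most that of a ball of this diameter, while the fraction of the unit ball that it occupies is at least half the measure of $A$. We need the numerical estimates
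$$\log\sin 0.25^\circ>-5.5,\qquad \log\sin 61^\circ>-0.134,$$
$$\log\sin 59.5^\circ<-0.148,\qquad \log\sin 50.5^\circ<-0.25 .$$

Take a maximal set of points at mutual distances greater than $0.5^\circ$. The caps of radius $0.25^\circ$ around them are disjoint, so there are $o(L)$ points. Hence the sphere can be partitioned into $o(L)$ cells, each contained in a cap of radius $0.5^\circ$. Cut each cell into as many pieces of measure $3/(4L)$ as possible. The leftovers have total measure $o(1)$, so we can select $L$ of the pieces. These are the vertices of $F$. The {\em center} of a piece is the center of the cap assigned to its cell. Two pieces are adjacent if their centers are at distance at least $118^\circ$, and near if this distance is at most $50^\circ$.

Let $\kappa$ be the measure of a cap of radius $61^\circ$. The ordered pairs of points at distance at least $119^\circ$ have measure $\kappa$. The selected pieces cover $3/4$ of the sphere, so the pairs of this kind with both points covered have measure at least $\kappa/2$. The two points of such a pair lie in adjacent pieces. Therefore $2e(F)\geq \frac89\kappa L^2\geq pL^2$. The union of the pieces in an independent set has diameter at most $119^\circ$, and thus
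$$\alpha(F)\leq \tfrac43 L(\sin 59.5^\circ+o(1))^d\leq\beta L .$$
This proves (i).

The pieces near a given one lie in a cap of radius $50.5^\circ$, so there are at most $\delta L$ of them. Their centers are at mutual distances at most $100^\circ$, which gives (ii).

Finally, let the unit vectors $a,b,x$ be the centers of the vertices of a triangle. Then $\|a+b\|\leq 2\cos 59^\circ$ and $\langle x,-(a+b)\rangle\geq 2\cos 62^\circ$. In particular $a+b\neq 0$. Since $\cos62^\circ/\cos 59^\circ>0.91>\cos 25^\circ$, the angle between $x$ and $-(a+b)$ is less than $25^\circ$. This implies (iii). \hfill $\Box$

\medskip
We now describe the random graph used for Theorem \ref{spindle}. Keep $F,L,p,\beta,\delta$ as above, and put
$$k=q^{24000},\quad m=q^{12006},\quad N=km=q^{36006},\quad R=\frac{qm}{p}=q^{12141},\quad M=\frac{RN}{L^2}.$$
These parameters satisfy
\begin{equation}
\label{par}
\beta Rm=\frac kq,\quad
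\frac{\delta^2R^2}{k}=q^{-218}=o(\beta),\quad
\frac{R^2}{k}=o(\beta m),\quad
\frac{L^2R^2}{N}=q^{-724},\quad
\frac{Lk}{N}=o(1).
\end{equation}

A {\em block} is a copy of $F$, with its nearness relation, given by an injection of $V(F)$ into $[N]=\{1,\ldots,N\}$. We use the same letter for a block and for its set of points. For a family $\C$ of blocks and $x\in[N]$, let $S_\C(x)$ consist of $x$ and all points that share a block of $\C$ with $x$. Let $T_\C(x)\subseteq S_\C(x)$ consist of $x$ and all points that are near $x$ in some block of $\C$. The relations $y\in S_\C(x)$ and $y\in T_\C(x)$ are symmetric. Two points $x,y$, possibly equal, are {\em $\C$-close} if $S_\C(x)\cap S_\C(y)\neq\emptyset$.

For $i=1,2$ let $\A_i$ be an indexed family of $M$ uniformly random blocks, all chosen independently. Call $B\in\A_i$ {\em clean} if no two distinct points of $B$ are $(\A_i\setminus\{B\})$-close. Let $\B_i$ be the family of clean blocks of $\A_i$, and let $\Gamma_i$ be the graph on $[N]$ formed by their edges. When $\C=\B_i$ we write $S_i$, $T_i$ and {\em $i$-close}. The definition of a clean block gives the following property.

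\begin{enumerate}
\item[$(*)$] If $x,y$ are distinct points of $B\in\B_i$, then no other block of $\A_i$ contains both of them, and $S_i(x)\cap S_i(y)=B$.
\end{enumerate}

It follows that {\em every set $T_i(x)$ is independent in $\Gamma_i$}. Indeed, suppose that $y,z\in T_i(x)$ are adjacent in $B\in\B_i$. By $(*)$ we have $x\in B$, and then, again by $(*)$, both $y$ and $z$ are near $x$ in $B$. This contradicts (ii).

Independently of the blocks, form a random set $V\subseteq[N]^2$ by including each pair independently with probability $1/k$. We write $u=(u_1,u_2)$ for $u\in V$. An ordered pair $(u,v)$ of elements of $V$ is {\em forbidden} if $V$ meets $T_1(u_1)\times T_2(v_2)$. The graph $G$ has vertex set $V$, and $u,v$ are joined by an edge of {\em color} $i\in\{1,2\}$ if
\begin{itemize}
\item $u_iv_i$ is an edge of $\Gamma_i$,
\item $u_{3-i}$ and $v_{3-i}$ are not $(3-i)$-close, and
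\item neither $(u,v)$ nor $(v,u)$ is forbidden.
\end{itemize}
The construction is symmetric in the two coordinates.

\begin{lemma}
\label{free}
The graph $G$ contains neither $K_4$ nor $H$.
\end{lemma}

\noindent
{\bf Proof.}\,
If $uv$ is an edge and $u_i,v_i$ are $i$-close, then $uv$ has color $i$, because the other color is excluded. As $T_i(x)$ is independent in $\Gamma_i$ and any two of its points are $i$-close, we conclude that
\begin{equation}
\label{ind}
\{u\in V: u_i\in T_i(x)\}\ \mbox{ is independent in $G$, for all $i$ and $x$.}
\end{equation}
In any triangle of $G$ two edges have the same color $i$. The $i$-th coordinates of the ends of the third edge are then $i$-close, so that edge has color $i$ as well. By $(*)$, the $i$-th coordinates of the three vertices form a triangle in a single block of $\B_i$. No edge has both colors, so two triangles $abw$ and $abu$ of $G$ have the same color $i$, and by $(*)$ they project into the same block. Thus $u_i\in T_i(w_i)$, by (iii). By (\ref{ind}) the vertices $u,w$ are not adjacent, so there is no $K_4$.

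In a copy of $H$, labeled as in Section 2, we would have $u_i\in T_i(w_i)$ and $v_j\in T_j(w_j)$ for some $i,j$. If $i=j$, then the edge $uv$ contradicts (\ref{ind}). Otherwise we may assume that $i=1$ and $j=2$. Then $w\in T_1(u_1)\times T_2(v_2)$, so $(u,v)$ is forbidden and again $uv$ is not an edge. \hfill $\Box$

\medskip
To bound $\alpha(G)$ we need two more lemmas. A {\em line} is a subset of $[N]^2$ obtained by fixing one coordinate. Part (c) below is where the gap between $\beta$ and $p$ is used.

\begin{lemma}
\label{typical}
Almost surely the following hold.
\begin{enumerate}
\item[(a)] We have $|V|\geq km^2/2$, every line contains at most $2m$ elements of $V$, and every point lies in at most $2R/L$ blocks of each $\A_i$. In particular, $|S_{\A_i}(x)|\leq 2R$ and $|T_{\A_i}(x)|\leq 2\delta R$ for all $i$ and $x$.
\item[(b)] $|V\cap(X\times Y)|<4k\log N$ for all $X,Y\subseteq[N]$ of size $k$.
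\item[(c)] For every independent set $I$ of $G$, every $i$ and every $z\in[N]$, at most $7k/q$ vertices $u\in I$ satisfy $u_i\in S_i(z)$.
\end{enumerate}
\end{lemma}

\noindent
{\bf Proof.}\,
The three quantities in (a) are binomial with means $km^2$, $m$ and $R/L$, which are positive powers of $N$. So (a) follows from the Chernoff bound and a union bound. In (b) the mean is $k$, and by (\ref{tail}) the probability of failure is at most $N^{2k}N^{-4k}=o(1)$.

By symmetry it suffices to prove (c) for $i=1$. Fix the blocks, and assume that they satisfy (a). Let $Z(x)$ be the union of the sets $T_2(w_2)$ over all $w\in V$ with $w_1\in T_1(x)$. Then $(u,v)$ is forbidden exactly when $v_2\in Z(u_1)$. We claim that a.s., for every ordered pair $x,x'$ of adjacent points of $\Gamma_1$ and every $y\in[N]$, each of the sets
$$\{v\in V: v_1=x',\ v_2\in Z(x)\},\qquad \{v\in V: v_1=x',\ v_2\mbox{ is $2$-close to }y\}$$
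has fewer than $\beta m/2$ elements.

For the first set, expose $V$ on the lines whose fixed first coordinate is in $T_1(x)$. This determines $Z(x)$, and unless (a) fails we have $|Z(x)|\leq 8m\delta^2R^2$. Since $T_1(x)$ is independent in $\Gamma_1$ and contains $x$, it does not contain $x'$. The size of the first set is therefore binomial with mean at most $8m\delta^2R^2/k$. The size of the second set is binomial with mean at most $4R^2/k$. Both means are $o(\beta m)$ by (\ref{par}). The claim follows from (\ref{tail}), as $N^2e^{-\beta m/2}=o(1)$.

Assume that (a) and the claim hold, and let $I$ be independent. Call $x$ {\em heavy} if at least $\beta m$ vertices of $I$ have first coordinate $x$. Suppose that two heavy points $x,x'$ are adjacent in $\Gamma_1$. By the claim we can choose $u\in I$ with $u_1=x$ and $u_2\notin Z(x')$. We can then choose $v\in I$ with $v_1=x'$ such that $v_2$ is neither in $Z(x)$ nor $2$-close to $u_2$. Then $uv$ is an edge, which is impossible.

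Hence, by (i), a block of $\B_1$ has at most $\beta L$ heavy points. It therefore contains the first coordinates of at most $\beta L\cdot 2m+L\cdot\beta m=3\beta Lm$ vertices of $I$. Summing over the blocks through $z$, and allowing for $z$ itself, we get at most $6\beta Rm+2m\leq 7k/q$ vertices. \hfill $\Box$

\medskip
We next show that the last two conditions in the definition of an edge exclude only a small fraction of the pairs in a large independent set. For $v\in V$ put
$$W(v)=\{w_1: w\in V,\ w_2\in T_2(v_2)\}.$$
This set depends only on $V$ and $\A_2$, and $(u,v)$ is forbidden exactly when $T_1(u_1)$ meets $W(v)$. For a family $\C$ of blocks, call a pair $u,v\in V$ {\em $\C$-free} if $u_1,v_1$ are not $\C$-close, $u_2,v_2$ are not $2$-close, and
$$T_\C(u_1)\cap W(v)=T_\C(v_1)\cap W(u)=\emptyset .$$

\begin{lemma}
\label{pairs}
Almost surely, in every independent set $U$ of $G$ consisting of $k$ vertices with distinct first coordinates, all but at most $k^2/1000$ ordered pairs are $\A_1$-free.
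\end{lemma}

\noindent
{\bf Proof.}\,
Put $h=400$. We first exclude some configurations of bounded size. Let $J$ be a fixed bipartite graph with a left and a right side. A {\em drawing} of $J$ in $\A_i$ places the vertices of $J$ at distinct points of $[N]$, and assigns to each edge a block of $\A_i$ containing its ends, so that edges with different left ends receive different blocks. A block assigned to $a\geq1$ edges has to contain $a+1$ specified points, and
$$M\Big(\frac LN\Big)^{a+1}=\frac RN\Big(\frac LN\Big)^{a-1}\leq\Big(\frac RN\Big)^a .$$
Distinct blocks are independent, so the expected number of drawings is $O(N^{v(J)}(R/N)^{e(J)})$.

Let $J_1$ be $K_{2,h}$ with two vertices on the left. Let $J_2$ be obtained from $K_{h,h}$ by subdividing each edge once, with the $2h$ original vertices on the left. For these graphs the estimate gives $O(N^2(R^2/N)^h)$ and $O(N^{2h}(R^2/N)^{h^2})$. Both are $o(1)$, so a.s. neither graph has a drawing in $\A_1$ or in $\A_2$.

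Next, fix blocks that satisfy Lemma \ref{typical}(a). Consider points $x_1,\ldots,x_h,y_1,\ldots,y_h$ such that the sets $T_{\A_1}(x_a)$ are pairwise disjoint and the sets $T_2(y_b)$ are pairwise disjoint. The $h^2$ products $T_{\A_1}(x_a)\times T_2(y_b)$ are then disjoint, and $V$ meets each of them with probability at most $4\delta^2R^2/k=4q^{-218}$. As $N^{2h}(4q^{-218})^{h^2}=o(1)$, a.s. there is no such choice of points for which $V$ meets all the products.

Assume now that these conclusions and those of Lemma \ref{typical} hold, and let $U$ be as in the statement. The estimates below are uniform in $U$. We use the following consequence of two applications of Jensen's inequality. If two independent samples $x,y$ from some distribution are related with probability $\xi$, then for independent samples $x_1,\ldots,x_h,y_1,\ldots,y_h$ from it,
\begin{equation}
\label{jensen}
\PP(x_a\mbox{ is related to }y_b\mbox{ for all }a,b)\geq\xi^{h^2}.
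\end{equation}

Let $(i,\C)$ be either $(1,\A_1)$ or $(2,\B_2)$, write $S=S_\C$, and let $\nu$ be the distribution of the $i$-th coordinate of a uniformly random vertex of $U$. Then $\nu(S(z))\leq 7/q$ for every $z$. For $i=1$ this holds because $|S(z)|\leq 2R$ and the first coordinates are distinct, and for $i=2$ it is Lemma \ref{typical}(c). We claim that two independent samples from $\nu$ are $\C$-close with probability $o(1)$.

Take $2h$ independent samples $x_1,\ldots,x_h,y_1,\ldots,y_h$ from $\nu$. With probability $1-O(1/q)$ none of them lies in the set $S(\cdot)$ of another. Whenever $y\notin S(x)$ we have $|S(x)\cap S(y)|<h$, since $J_1$ has no drawing. Given two such samples, a third one lies with them in a common set $S(z)$ with probability at most $7h/q$. So with probability $1-O(1/q)$ it is also true that no set $S(z)$ contains three of the samples.

Suppose that both properties hold and that every $x_a$ is $\C$-close to every $y_b$. Choose $z_{ab}\in S(x_a)\cap S(y_b)$. By the first property the samples are distinct, no block of $\C$ contains two of them, and no $z_{ab}$ is a sample. By the second, the points $z_{ab}$ are distinct. This gives a drawing of $J_2$, which is impossible. So the left side of (\ref{jensen}) is $O(1/q)$, and the claim follows.

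Finally, take independent uniform samples $u^1,\ldots,u^h,v^1,\ldots,v^h$ from $U$. By the claim, with probability $1-o(1)$ the sets $T_{\A_1}(u^a_1)$ are pairwise disjoint, and so are the sets $T_2(v^b_2)$. In that case $V$ misses one of their products, that is, $T_{\A_1}(u_1^a)\cap W(v^b)=\emptyset$ for some $a,b$. By (\ref{jensen}), only $o(k^2)$ ordered pairs in $U$ have $T_{\A_1}(u_1)\cap W(v)\neq\emptyset$. Thus each condition in the definition of an $\A_1$-free pair fails for $o(k^2)$ pairs. \hfill $\Box$

\medskip
\noindent
{\bf Proof of Theorem \ref{spindle}.}\,
We show that a.s. $G$ has no independent set of $k$ vertices with distinct first coordinates. By symmetry the same then holds for the second coordinate, and Lemma \ref{typical}(b) gives $\alpha(G)<4k\log N$. As $km^2=q^{48012}$, the theorem follows from Lemmas \ref{free} and \ref{typical}(a).

Fix $V$ and $\A_2$ satisfying their conditions in Lemma \ref{typical}(a), so that $|W(v)|\leq 4\delta Rm\leq k$ for all $v\in V$. The blocks $B_1,\ldots,B_M$ of $\A_1$ are still uniform and independent. Fix also a set $U$ of $k$ vertices with distinct first coordinates, and let $U_1$ be the set of these coordinates. Call a family $\C$ of blocks {\em tame} if every point lies in at most $2R/L$ of its blocks, and all but at most $k^2/1000$ ordered pairs in $U$ are $\C$-free. Subfamilies of a tame family are tame. Let $\mathcal{E}$ be the event that $U$ is independent and $\A_1$ is tame. It is enough to prove that
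\begin{equation}
\label{goal}
\PP(\mathcal{E})\leq e^{-qk/100}.
\end{equation}
Indeed, there are at most $N^{2k}=e^{O(k\log q)}$ choices of $U$, and by Lemmas \ref{typical} and \ref{pairs} a.s. $\A_1$ is tame for every independent choice.

Call a block $B$ a {\em candidate} if it meets $U_1$ in exactly two points $u_1,v_1$, where $u,v\in U$, these two points are adjacent in $B$, and no other point of $B$ lies in $W(u)\cup W(v)$. A family $\C$ {\em kills} this candidate if the pair $u,v$ is not $\C$-free, or if two distinct points of $B$ are $\C$-close. If $\C$ kills $B$, then so does every larger family, and so does some subfamily of $\C$ with at most two blocks.

Suppose that $B\in\A_1$ is a candidate which is not killed by $\C=\A_1\setminus\{B\}$. Then $B$ is clean, so $u_1v_1$ is an edge of $\Gamma_1$. Also $u_2,v_2$ are not $2$-close. By (ii), $v_1$ is not near $u_1$ in $B$, and hence
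$$T_1(u_1)\subseteq T_\C(u_1)\cup(B\setminus\{u_1,v_1\}).$$
The right side misses $W(v)$, so $(u,v)$ is not forbidden, and similarly neither is $(v,u)$. Thus $uv$ is an edge of $G$. Consequently, if $\mathcal{E}$ holds, then every candidate in $\A_1$ is killed by a family of at most two other blocks of $\A_1$.

Two given points are adjacent in a random block with probability $\pi_0=2e(F)/(N(N-1))$. Put $\pi=\binom k2\pi_0$ and $\mu=M\pi$. By (i),
$$\mu\geq(1-o(1))\frac{k^2}{2}\cdot\frac{MpL^2}{N^2}=(1-o(1))\frac{k^2pR}{2N}=(1-o(1))\frac{qk}{2}.$$
Condition on the event that a given ordered edge of $F$ is mapped to a given pair $u_1,v_1$ of points of $U_1$. Each other point of the block, given all the rest, is uniform on more than $N-L$ points. So the probability that one of them lies in $U_1\cup W(u)\cup W(v)$ is at most $3kL/(N-L)=o(1)$. It follows that a random block is a candidate with probability $(1-o(1))\pi$. By the Chernoff bound, the number $Y$ of candidates in $\A_1$ satisfies $\PP(Y<\mu/2)\leq e^{-\mu/10}$.

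Now let $\C$ be a fixed tame family. At most $4R^2$ points are $\C$-close to any given point. Under the same conditioning, the probability that the block has a $\C$-close pair of distinct points other than $\{u_1,v_1\}$ is therefore at most $4L^2R^2/(N-L)=o(1)$. If the pair $u,v$ is $\C$-free, this is the only way in which the block can be killed. Hence
\begin{equation}
\label{kill}
\PP(\mbox{a random block is a candidate killed by }\C)\leq\Big(\frac1{1000}+o(1)\Big)\pi\leq\frac{\pi}{500}.
\end{equation}

To apply (\ref{kill}) we separate the candidates from the blocks that kill them. Choose a uniformly random subset $K\subseteq[M]$, independently of everything else, and let $\C_K=\{B_j:j\in K\}$. Let $X$ be the number of $j\notin K$ for which $B_j$ is a candidate killed by $\C_K$. Fix any outcome of $\A_1$ in $\mathcal{E}$. Each of its candidates is counted by $X$ with probability at least $1/8$, since it suffices that its own index is outside $K$ and at most two other specified indices are in $K$. As $X\leq Y$, we get $X\geq Y/16$ with probability at least $1/16$. Moreover, $\C_K$ is tame. Therefore
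$$\PP(\mathcal{E}\mbox{ and }Y\geq\mu/2)\leq 16\,\PP(\C_K\mbox{ is tame and }X\geq\mu/32).$$
To bound the right side, expose $K$ and $\C_K$ first. If $\C_K$ is tame, then by (\ref{kill}) the variable $X$ is binomial with mean at most $\mu/500$. By (\ref{tail}) it reaches $\mu/32$ with probability at most $e^{-\mu/32}$. Altogether $\PP(\mathcal{E})\leq e^{-\mu/10}+16e^{-\mu/32}$, which implies (\ref{goal}). \hfill $\Box$

\medskip
\noindent
{\bf Proof of Theorem \ref{main}.}\,
Let $q$ be the least positive integer with $q^{48012}\geq 2n$, and take an induced subgraph on $n$ vertices of the graph in Theorem \ref{spindle}. Its independence number is $O(n^{2000/4001}\log n)$. It remains to check that a graph on seven vertices with no independent triple and no $K_4$ contains $H$ (compare \cite{BS}).

The complement $J$ of such a graph is triangle-free and has $\alpha(J)\leq3$. The complement $\overline H$ of $H$ is a $5$-cycle in which two consecutive vertices are each replaced by two nonadjacent twins. We have to show that $J$ is a subgraph of $\overline H$. Since $\alpha(J)\leq 3$, the graph $J$ is not bipartite. If its shortest odd cycle has length $7$, then $J=C_7$, and $\overline H$ contains the cycle $w\,u\,a'\,a\,b'\,b\,v$.

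Otherwise $J$ consists of an induced cycle $x_1\ldots x_5$, with indices modulo $5$, and two more vertices $y,z$. As $J$ is triangle-free, the neighbors of $y$ on the cycle lie in some pair $P_i=\{x_{i-1},x_{i+1}\}$, and those of $z$ lie in some $P_j$. If $j=i\pm1$, then $J$ is a subgraph of $\overline H$, with $y$ and $z$ as the twins of $x_i$ and $x_j$.

If $y,z$ are not adjacent, then indeed $j=i\pm1$. Otherwise $J$ would have the independent set $\{y,z,x_i,x_{i+2}\}$, when $j=i$, or $\{y,z,x_i,x_j\}$, when $j=i\pm2$. If $y,z$ are adjacent, then their neighborhoods on the cycle are disjoint. The pairs $P_1,\ldots,P_5$ are the edges of a $5$-cycle, and any two disjoint cliques of a $5$-cycle extend to disjoint edges. So we may choose $P_i$ and $P_j$ disjoint, and this forces $j=i\pm1$. \hfill $\Box$

\section{Remarks}

Theorem \ref{spindle} gives the lower bound
$$r(H,K_t)\geq\Omega\big((t/\log t)^{2.0005}\big)$$
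for the Ramsey number of the spindle versus a clique. The spindle has $11$ edges and all its proper subgraphs are $2$-degenerate, so any $j\geq2$ of its vertices span at most $2j-3$ edges. For this reason the usual arguments with binomial random graphs yield only $t^{2-o(1)}$. Erd\H{o}s, Faudree, Rousseau and Schelp \cite{EFRS} (see also \cite{BGS}) asked whether every graph with this sparsity property is Ramsey size-linear, meaning that its Ramsey number versus any graph with $e$ edges and no isolated vertices is $O(e)$. The bound above shows that the spindle is not.

We made no attempt to optimize the exponent $2000/4001$. The gain comes from the ratio $p/\beta$ in Theorem \ref{sphere}, and ultimately from the inequality $\sin\theta>\sin(\theta/2)$, which holds for $0<\theta<120^\circ$. Triangles on the sphere are nearly rigid only when $\theta$ is close to $120^\circ$, so the gain from this building block is small. The correct exponent in (\ref{e11}) remains open.

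A graph in which any $3t-3$ vertices contain $t$ independent ones has no $t-1$ disjoint triangles. Hence $f(n,3t-3,t)=\Omega(\sqrt n)$ for every fixed $t\geq2$. It would be interesting to determine for which $t$ one more vertex suffices to break this bound, that is, for which $t$ there is a constant $c>0$ with $f(n,3t-2,t)\leq n^{1/2-c}$ for all large $n$. For $t=2$ this follows from the classical lower bounds for $r(K_4,K_\ell)$, and Theorem \ref{main} settles the case $t=3$.

\end{document}
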